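\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\m}[1]{\boldsymbol{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Cascaded Structurally Random Matrices Have the Moments and the Sensing Performance of Random Rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}
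\maketitle

\begin{abstract}
A structurally random matrix randomizes a signal, applies a fast transform and subsamples the result. This paper shows that repeating the first two steps produces a general substitute for a uniformly random $N\times N$ orthogonal matrix. With $\cO(1/\gamma)$ repetitions, and outside an event of negligible probability, every nonnegative polynomial of degree at most $N^{1-\gamma}$ in the matrix entries has its Haar expectation up to a factor $1\pm N^{-3}$. When the randomizer also rotates pairs of samples, every degree $t\le N^2$ is reached with multiplication time $(N+t)\log^{\cO(1)}N$. This is optimal among all linear circuits up to the logarithmic factor, whereas spectral gap arguments require time of order $Nt$. As a consequence, no adaptive algorithm making $q$ slightly noisy matrix--vector products can distinguish $q\log^{\cO(1)}N$ repetitions from a Haar matrix. Moreover, one sensing ensemble with nearly linear multiplication time has the Gaussian phase transition, including the leading constant, for every signal and every convex regularizer.
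\end{abstract}

\section{Introduction}

\IEEEPARstart{I}{n} compressed sensing \cite{CRT,Donoho}, a structured signal $\m x\in\R^N$ is recovered from $M<N$ measurements $\m y=\m\Phi\m x$. The decoder is usually an iterative algorithm or a convex program
\begin{equation}\label{eq:program}
\min_{\m z}\ \varphi(\m z)\quad\text{s.t.}\quad \m\Phi\m z=\m y .
\end{equation}
For example, one takes $\varphi(\m z)=\|\m\Psi^T\m z\|_1$ when $\m x$ is sparse in a basis $\m\Psi$.

The theory is most precise when $\m\Phi$ is Gaussian, or consists of rows of a matrix $\m Q$ drawn from the Haar measure on the orthogonal group $O(N)$. The number of measurements at which (\ref{eq:program}) starts to succeed is then known for every $\varphi$ and $\m x$ \cite{ALMT}, and the error of message passing algorithms can be predicted exactly \cite{BMN,VAMP}. These matrices, however, take $MN$ operations to apply.

Do, Gan, Nguyen and Tran \cite{SRM} proposed the \emph{structurally random matrix} (SRM) $\sqrt{N/M}\,\m D\m F\m R$ as a fast replacement. Here $\m R$ flips signs or permutes samples at random, $\m F$ is a fast orthogonal transform and $\m D$ subsamples. They proved that it is incoherent with any fixed basis and deduced recovery guarantees of the right order. Most later work on fast matrices follows the same pattern: one property of Gaussian matrices is selected and proved again. Experiments suggest a much broader agreement, down to the location of phase transitions \cite{DT}. One would like a theorem that transfers whole classes of results at once. We use the following notion.

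\begin{dfn}
A random matrix $\m U\in O(N)$ is a \emph{$t$-design with relative error $\epsilon$} if every real polynomial $f$ of degree at most $t$ in the $N^2$ entries satisfies
\begin{equation}\label{eq:design}
|\E f(\m U)-\E f(\m Q)|\le\epsilon\,\E|f(\m Q)|.
\end{equation}
It is an \emph{exact} $t$-design if $\epsilon=0$.
\end{dfn}

Any tail bound for $\m Q$ that comes from Markov's inequality for a nonnegative polynomial of degree $t$ then holds for $\m U$, up to the factor $1+\epsilon$. Also, no polynomial of degree $t$ separates the two ensembles by more than $\epsilon$ standard deviations.

The difficulty is to make $t$ large. Union bounds over $K$-sparse signals use degrees of order $K\log(N/K)$. A single Hadamard SRM already fails at degree four, because all its entries have the same magnitude. Kac's walk of random plane rotations was recently shown to deceive polynomials of degree $t$ after about $Nt^2$ steps \cite{PSV}, and its spectral gap \cite{Maslen} gives $\cO(Nt\log N)$ steps. In nearly linear time, these bounds reach only polylogarithmic degree. We replace the product $Nt$ by the sum $N+t$.

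\section{Compressive Sensing with Cascaded Structurally Random Matrices}

\subsection{Overview}

A \emph{cascade of depth $L$} and its sensing matrix are defined by
\begin{equation}\label{eq:cascade}
\m U=\m R_{2L}\m F\m R_{2L-1}\m F\cdots\m F\m R_1\m F\m R_0,\qquad
\m\Phi=\sqrt{N/M}\,\m D\m U,
\end{equation}
where:
\begin{itemize}
\item $\m F\in O(N)$ is fixed and $\max_{i,j}|F_{ij}|\le\kappa/\sqrt N$. The Walsh--Hadamard transform has $\kappa=1$, and the DCT has $\kappa=\sqrt2$.
\item $\m R_0,\dots,\m R_{2L}$ are independent randomizers. A \emph{sign randomizer} is a uniformly random signed permutation matrix, that is, the product of the local and global randomizers of \cite{SRM}. A \emph{phase randomizer} is a product $\m R'\m T\m R''$ of independent factors. Here $\m R'$ and $\m R''$ are sign randomizers, and $\m T$ rotates each coordinate plane $(2i-1,2i)$, $i\le N/2$, by an independent uniform angle.
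\item $\m D$ keeps the first $M$ coordinates.
\end{itemize}
When $\m F$ is a fast transform, $\m U$ and $\m U^T$ are applied in $\cO(LN\log N)$ operations. We prove that the cascade has the following features. The first two hold conditionally on an event of probability at least $1-N^{-4}$.
\begin{itemize}
\item \emph{Almost linear degree at constant depth}: depth $\lceil15/\gamma\rceil$ with sign randomizers gives an $N^{1-\gamma}$-design (Theorem~\ref{thm:const}).
\item \emph{Every degree at nearly optimal cost}: depth $(1+t/N)\log^{\cO(1)}N$ with phase randomizers gives a $t$-design (Theorems~\ref{thm:all} and~\ref{thm:lower}).
\item \emph{Universality over algorithms}: at depth $q\log^{\cO(1)}N$, any procedure that makes $q$ products with polynomially small noise has nearly the same output distribution as with a Haar matrix (Theorem~\ref{thm:alg}).
\item \emph{Universality over convex programs}: at polylogarithmic depth, every program (\ref{eq:program}) has the Gaussian recovery threshold (Theorem~\ref{thm:cone}).
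\end{itemize}
The last two statements also use phase randomizers.

The method extends the incoherence analysis of \cite{SRM} from $\R^N$ to all irreducible representations of $O(N)$. A spectral gap gains a fixed factor at each stage, which must overcome a dimension as large as $N^t$. Section~\ref{sec:inc} shows that the gain is in fact exponential in the degree, until it saturates at $\exp(-N/\log^{\cO(1)}N)$. Section~\ref{sec:perf} derives the four features. Section~\ref{sec:disc} proves the lower bound and discusses related work. The published tools that we use are stated in the appendices.

\subsection{Notations}

Positive constants $C,c$ depend only on $\kappa$, and $N$ is always larger than such a constant. The norm $\|\cdot\|$ is the Euclidean or the operator norm. We write $\m W_{\cT\cS}$ for the submatrix with rows in $\cT$ and columns in $\cS$.

Representations are complex and unitary. An irreducible representation $\rho$ of $O(N)$ has dimension $d_\rho$. Its \emph{degree} is the least $k$ such that $\rho$ occurs in $(\C^N)^{\otimes k}$. Thus
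\begin{equation}\label{eq:dim}
\sum_{\deg\rho=k}d_\rho\le N^k .
\end{equation}
A tensor is \emph{traceless} if contracting any two of its indices gives zero. Contractions commute with $O(N)$ and lower the order of a tensor. Hence, if $\deg\rho=k$, every copy of $\rho$ in $(\C^N)^{\otimes k}$ consists of traceless tensors.

For a sign randomizer $\m R$ and the rotation layer $\m T$, put
\[
\Pi_\rho=\E\rho(\m R),\qquad P_\rho=\E\rho(\m T).
\]
These are averages over compact subgroups, and so they are the orthogonal projections onto the corresponding fixed vectors.

For a representation of $SO(n)$ or $O(n)$, let $X(\m u,\m v)=d\rho(\m u\m v^T-\m v\m u^T)$ and $X_{ab}=X(\m e_a,\m e_b)$. These operators are skew-adjoint. The operators $H_j=\mathrm{i}X_{2j-1,2j}$ are self-adjoint and commute, and $P_\rho$ projects onto their common kernel. The Casimir operator $\sum_{a<b}X_{ab}^*X_{ab}$ acts on an irreducible representation as a scalar $\omega_\rho$. Finally, $\tau$ denotes the trace divided by the dimension.

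\section{Incoherence Analysis}\label{sec:inc}

\subsection{Incoherence on Sparse Vectors}

Let $\Lambda=C_0\log^2N$, where $C_0\ge1$ is a sufficiently large constant.

\begin{dfn}
A matrix $\m W\in O(N)$ is \emph{spreading} if $\|\m W_{\cT\cS}\|\le\Lambda\sqrt{k/N}$ for all $k\le N$ and all $|\cS|,|\cT|\le k$.
\end{dfn}

The following standard consequence of \cite{RV} is our only use of the assumption on $\m F$.

\begin{lem}\label{lem:spread}
For a randomizer $\m R$ of either type, $\m W=\m F\m R\m F$ is spreading with probability at least $1-N^{-6}$.
\end{lem}

\begin{proof}
Write $\m R=\mathrm{diag}(\m\varepsilon)\widetilde{\m R}$ with i.i.d.\ signs $\varepsilon_i$ independent of $\widetilde{\m R}$, and condition on $\widetilde{\m R}$. Each row of $\widetilde{\m R}$ has at most two nonzero entries, so the orthogonal matrix $\widetilde{\m R}\m F$ has entries bounded by $\kappa\sqrt{2/N}$. Let $\m f_i$ be the columns of $\m F$ and $\m f_i'$ the rows of $\widetilde{\m R}\m F$. Then $\m W$ is an off-diagonal block of $\sum_i\varepsilon_i\m x_i\m x_i^T$, where $\m x_i=(\m f_i,\m f_i')\in\R^{2N}$, and $\|\sum_i\m x_i\m x_i^T\|=2$.

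Put $\xi_k=\max_{|\cS|,|\cT|\le k}\|\m W_{\cT\cS}\|$. The Rudelson--Vershynin inequality (Appendix~\ref{app:prob}) with $r=2k$ gives $\E\xi_k\le C\log^2N\sqrt{k/N}$. Moreover, $\xi_k$ is the maximum of $\sum_i\varepsilon_i\langle\m u,\m f_i\rangle\langle\m f_i',\m v\rangle$ over $k$-sparse unit vectors $\m u,\m v$. It is therefore convex and $\kappa\sqrt{k/N}$-Lipschitz in $\m\varepsilon$. Convex concentration with deviation $\log^2N$ and a union bound over $k$ finish the proof.
\end{proof}

\subsection{Incoherence in Representations of Low Degree}

Define
\[
\vartheta_k=64\Lambda\,(k/N)^{1/4}.
\]

\begin{thm}\label{thm:low}
Let $\m W$ be spreading and let $\rho$ be irreducible of degree $1\le k\le N$. Then
\[
\|\Pi_\rho\,\rho(\m W)\,\Pi_\rho\|\le\vartheta_k^{\,k}.
\]
In addition, $\Pi_\rho=0$ if $k\le3$.
\end{thm}

Sign invariance forces every coordinate that occurs in a tensor index to occur at least twice. Tracelessness effectively raises this to four times. A union bound over supports of size $k/4$ then costs less than the spreading property gains. The next lemma makes this precise. For $\cS\subset\{1,\dots,N\}$, let $h_\cS$ be the part of a tensor $h$ carried by the indices $(i_1,\dots,i_k)$ whose set of values is exactly $\cS$.

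\begin{lem}\label{lem:support}
Let $1\le k\le N$, and let $h\in(\C^N)^{\otimes k}$ be traceless and fixed by all signed permutations. Then
\[
\sum_{\cS}\|h_\cS\|\le 8^k(N/k)^{k/8}\|h\|,
\]
and $h=0$ if $k\le3$.
\end{lem}

\begin{proof}
An index $(i_1,\dots,i_k)$ partitions $\{1,\dots,k\}$ into blocks of positions with equal values. By permutation invariance, the entry of $h$ depends only on this partition $\pi$. We call it $h(\pi)$. By sign invariance, $h(\pi)=0$ unless all blocks have even size. So we may assume that $k$ is even, and we consider only partitions with even blocks. For $1\le s\le k/2$, put
\[
a_s=\sum_{\pi\text{ with }s\text{ blocks}}|h(\pi)|^2,\qquad
m_s=\sum_{|\cS|=s}\|h_\cS\|=\binom Ns\sqrt{s!\,a_s},
\]
and put $a_0=m_0=0$. Let $s_0=\lfloor k/4\rfloor$. The tensors $h_\cS$ are orthogonal, so for $s\le s_0$,
\begin{equation}\label{eq:few}
m_s\le\binom Ns^{1/2}\|h\|\le(4eN/k)^{k/8}\|h\|.
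\end{equation}

Now let $\pi$ have $s=s_0+i$ blocks, with $i\ge1$. If $j$ of them are pairs, then $k\ge2j+4(s-j)$. Hence $j\ge2s-k/2\ge2i-1\ge i$.

Take a pair $p$ of $\pi$, give distinct values to the other $s-1$ blocks, and contract the two positions of $p$. Tracelessness gives
\[
(N-s+1)\,h(\pi)=-\sum_{\beta\ne p}h(\pi_{p,\beta}),
\]
where $\pi_{p,\beta}$ is obtained by merging $p$ with the block $\beta$. Since $\sum_{\beta\neq p}(|\beta|+1)\le3k/2$, the Cauchy--Schwarz inequality yields
\[
(N-s+1)^2|h(\pi)|^2\le\frac{3k}2\sum_{\beta\ne p}\frac{|h(\pi_{p,\beta})|^2}{|\beta|+1}.
\]
Sum this over $\pi$ and its pairs $p$. A given partition with $s-1$ blocks appears on the right once for each way of splitting a pair off one of its blocks $\beta'$. Its total weight is at most $\sum_{\beta'}\binom{|\beta'|}2/(|\beta'|-1)=k/2$. Therefore
\[
i\,(N-s+1)^2a_s\le\tfrac34k^2a_{s-1}.
\]
Because $s>k/4$, this gives
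\[
m_s^2\le\frac{3k^2}{4si}\,m_{s-1}^2\le\frac{3k}{i}\,m_{s-1}^2,
\qquad\text{and so}\qquad
m_{s_0+i}^2\le\frac{(3k)^i}{i!}\,m_{s_0}^2\le e^{3k}m_{s_0}^2 .
\]
For $k=2$ we have $s_0=0$, and thus $h=0$. In general, the claim follows from (\ref{eq:few}) and $\frac k2e^{3k/2}(4e)^{k/8}\le8^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Realize $\rho$ on traceless tensors of order $k$. Let $h,h'$ be unit vectors in the range of $\Pi_\rho$. By Lemma~\ref{lem:support}, there are none if $k\le3$. Since $h_\cS\in(\C^\cS)^{\otimes k}$ and $h'_\cT\in(\C^\cT)^{\otimes k}$,
\[
|\langle h',\m W^{\otimes k}h\rangle|
\le\sum_{|\cS|,|\cT|\le k}\|\m W_{\cT\cS}\|^k\,\|h'_\cT\|\,\|h_\cS\|
\le\Lambda^k(k/N)^{k/2}\cdot64^k(N/k)^{k/4}=\vartheta_k^{\,k}.\qedhere
\]
\end{proof}

To pass from representations to polynomials, let $\hat f(\rho)=\E f(\m Q)\rho(\m Q)^*$. Then $\|\hat f(\rho)\|\le\E|f(\m Q)|$. Fourier inversion (Appendix~\ref{app:rep}) shows that every random $\m V\in O(N)$ satisfies
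\begin{equation}\label{eq:fourier}
|\E f(\m V)-\E f(\m Q)|\le\E|f(\m Q)|\sum_{\rho\ne1,\ \hat f(\rho)\ne0}d_\rho^2\,\|\E\rho(\m V)\| .
\end{equation}
Only representations of degree at most $\deg f$ enter the sum.

\begin{cor}\label{cor:low}
Let $\m V=\m R^{(\ell)}\m W_\ell\cdots\m R^{(1)}\m W_1\m R^{(0)}$, where the $\m W_j$ are fixed spreading matrices and the $\m R^{(j)}$ are independent randomizers, each of either type. If $t\le N$ and $\vartheta_t^{\,\ell}\le N^{-3}$, then
\[
\sum_{1\le\deg\rho\le t}d_\rho^2\,\|\E\rho(\m V)\|\le2N^{-4}.
\]
In particular, $\m V$ is a $t$-design with relative error $2N^{-4}$.
\end{cor}

\begin{proof}
Each $\E\rho(\m R^{(j)})$ equals $\Pi_\rho$ or $\Pi_\rho P_\rho\Pi_\rho$. If $\deg\rho=k\le t$, Theorem~\ref{thm:low} gives $\|\E\rho(\m V)\|\le\vartheta_k^{\,k\ell}\le N^{-3k}$, and this norm vanishes for $1\le k\le3$. By (\ref{eq:dim}), the sum is at most $\sum_{k\ge4}N^{-k}$. The last claim follows from (\ref{eq:fourier}).
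\end{proof}

\subsection{Incoherence in Representations of High Degree}

Supports carry no information once the degree exceeds $N$. The next theorem shows that a design of moderate order, followed by one rotation layer, contracts representations of every higher degree. Put $\alpha=2^{-8}$.

\begin{thm}\label{thm:high}
Let $s\le N/20$ be a positive integer, and let $\m V$ be an $8s$-design with relative error at most $1$. Then every irreducible representation $\rho$ of $O(N)$ satisfies
\[
\|P_\rho\,\E\rho(\m V)\|^2\le2\exp\Big(-\alpha s\,\frac{\omega_\rho}{\omega_\rho+N^2}\Big).
\]
\end{thm}

The proof has three steps:
\begin{itemize}
\item bounding the moments of the generators in terms of the Casimir value;
\item constructing a polynomial in $H_1,\dots,H_s$ that dominates $P_\rho$ and has exponentially small trace;
\item observing that its conjugate by $\rho(\m V)$ has degree $8s$ in $\m V$, whatever the degree of $\rho$.
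\end{itemize}

In the next two lemmas, $\Gamma\ge N^2$ is fixed and $\phi(x)=(1-\alpha N^2x^2/\Gamma)^2$. An irreducible representation of $SO(n)$ is called \emph{admissible} if $0.9N\le n\le N$ and its Casimir value satisfies $\omega\le\Gamma-N^2$. We then write $u=\omega/\Gamma$ and $B_a=\sum_bX_{ab}^*X_{ab}$.

\begin{lem}\label{lem:moments}
In every admissible representation,
\begin{align}
\tau\big(e^{\theta B_1/\Gamma}\big)&\le e^{8u\theta/n}\qquad(0\le\theta\le n/8),\label{eq:expB}\\
\tau\big(\phi(H_1)^2\big)&\le e^{-4\alpha u}.\label{eq:phi}
\end{align}
\end{lem}

\begin{proof}
Let the representation act on a space $\mathcal V$ of dimension $d$, with highest weight $\lambda$. On $\mathcal V\otimes\C^n$, consider the self-adjoint operator $\mathcal X=\sum_{a,b}X_{ab}\otimes\m e_a\m e_b^T$. The Casimir operator of $\mathcal V\otimes\C^n$ is $\omega+(n-1)-2\mathcal X$. By Appendix~\ref{app:rep}, its eigenvalues differ from $\omega$ by at most $2\lambda_1+n-1$, and $\lambda_1^2\le\omega$. Hence $\|\mathcal X\|\le\sqrt\omega+n$, and $\|\mathcal X\|^2\le2\Gamma$.

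Define $Z_a:\mathcal V\to\mathcal V\otimes\C^n$ by $Z_av=\sum_bX_{ab}v\otimes\m e_b$. Using $X_{ab}^*=X_{ba}=-X_{ab}$, we find
\[
\sum_aZ_a^*Z_a=2\omega I,\qquad\sum_aZ_aZ_a^*=\mathcal X^2,\qquad\tr\mathcal X^2=2\omega d .
\]
Let $Z=\sum_ag_aZ_a$, where $\m g$ is a standard Gaussian vector. Then $Z^*Z=\sum_bX(\m g,\m e_b)^*X(\m g,\m e_b)$. This sum is the same for every orthonormal basis $(\m e_b)$, so $Z^*Z$ is unitarily conjugate to $\|\m g\|^2B_1$.

Apply the matrix Khintchine inequality (Appendix~\ref{app:prob}) to the self-adjoint operators $\left(\begin{smallmatrix}0&Z_a^*\\Z_a&0\end{smallmatrix}\right)$. Since $\E\|\m g\|^{2p}\ge n^p$, we obtain for every integer $p\ge1$
\begin{equation}\label{eq:Bp}
n^p\,\tau(B_1^p)\le(2p-1)!!\,\frac{(2\omega)^p+2\omega(2\Gamma)^{p-1}}2\le(2p-1)!!\;u\,(2\Gamma)^p .
\end{equation}
As $(2p-1)!!\le2^pp!$, it follows that $\tau(e^{\theta B_1/\Gamma})\le1+u\sum_{p\ge1}(4\theta/n)^p\le1+8u\theta/n$. This proves (\ref{eq:expB}).

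Next, $\sum_{b\ge2}g_b\,\mathrm iX_{1b}$ is unitarily conjugate to $(\sum_{b\ge2}g_b^2)^{1/2}H_1$. A second application of the Khintchine inequality gives
\[
(n-1)^p\,\tau(H_1^{2p})\le(2p-1)!!\,\tau(B_1^p).
\]
Put $Y=N^2H_1^2/\Gamma$. By (\ref{eq:Bp}) and $n(n-1)\ge N^2/2$, we have $\tau(Y^p)\le((2p-1)!!)^2\,4^pu$. All the $X_{ab}$ with $a\ne b$ are conjugate, so $\tau(H_1^2)=\omega/\binom n2$ and $\tau(Y)\ge2u$. Dropping the negative cubic term,
\[
\tau\big((1-\alpha Y)^4\big)\le1-8\alpha u+864\,\alpha^2u+105^2\cdot256\,\alpha^4u\le1-4\alpha u .
\]
This proves (\ref{eq:phi}).
\end{proof}

\begin{lem}\label{lem:trace}
Let $0\le j\le s\le N/20$. Every admissible representation of $SO(N-2s+2j)$ satisfies
\[
\tau\big(\phi(H_1)\cdots\phi(H_j)\big)\le e^{-\alpha ju}.
\]
\end{lem}

\begin{proof}
We use induction on $j$. The case $j=0$ is trivial. Assume the claim for some $j<s$, and take an admissible representation of $SO(n)$ with $n=N-2s+2(j+1)$.

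Decompose it into irreducible components under $SO(2)\times SO(n-2)$. On each component, $H_1$ and $\Omega=\sum_{3\le a<b}X_{ab}^*X_{ab}$ are scalars. Moreover,
\[
0\preceq\omega-\Omega\preceq B_1+B_2 .
\]
Each component is thus admissible for $SO(n-2)$, and the induction hypothesis applies there to $H_2,\dots,H_{j+1}$. Put $\beta=\alpha j$. Summing over the components and using Cauchy--Schwarz,
\[
\tau\big(\phi(H_1)\cdots\phi(H_{j+1})\big)
\le\tau\big(\phi(H_1)e^{-\beta\Omega/\Gamma}\big)
\le e^{-\beta u}\,\tau\big(\phi(H_1)^2\big)^{1/2}\,\tau\big(e^{2\beta(\omega-\Omega)/\Gamma}\big)^{1/2}.
\]
The function $A\mapsto\tr e^A$ is monotone and convex on self-adjoint operators, and $B_1$ and $B_2$ are conjugate. Together with (\ref{eq:expB}) and $j\le n/18$, this gives
\[
\tau\big(e^{2\beta(\omega-\Omega)/\Gamma}\big)\le\tau\big(e^{4\beta B_1/\Gamma}\big)\le e^{32u\beta/n}\le e^{2\alpha u}.
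\]
By (\ref{eq:phi}), the whole expression is at most $e^{-\beta u-2\alpha u+\alpha u}=e^{-\alpha(j+1)u}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Take $\Gamma=\omega_\rho+N^2$ and $A=\phi(H_1)\cdots\phi(H_s)$. The $H_j$ commute, $\phi\ge0$ and $\phi(0)=1$, so $P_\rho\preceq A$. For a unit vector $v$, Jensen's inequality gives
\[
\|P_\rho\E\rho(\m V)v\|^2\le\E\|P_\rho\rho(\m V)v\|^2\le\E f(\m V),\qquad
f(\m V)=\langle v,\rho(\m V)^{-1}A\rho(\m V)v\rangle .
\]
The operator $A$ has degree $4s$ in the generators, and
\[
\rho(\m V)^{-1}X_{ab}\,\rho(\m V)=\sum_{a',b'}V_{aa'}V_{bb'}X_{a'b'} .
\]
Hence $f$ is a nonnegative polynomial on $O(N)$ of degree at most $8s$, and $\E f(\m V)\le2\E f(\m Q)$. By Schur's lemma, $\E f(\m Q)=\tau(A)$. Now apply Lemma~\ref{lem:trace} with $j=s$ to each $SO(N)$-component of $\rho$.
\end{proof}

It remains to relate the Casimir value to the degree.

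\begin{lem}\label{lem:casimir}
If $t\le N$, $\deg\rho>t$ and $\Pi_\rho\ne0$, then $\omega_\rho\ge tN/2$.
\end{lem}

\begin{proof}
Let $\lambda$ be the highest weight of an $SO(N)$-component of $\rho$, and put $k=\sum_i|\lambda_i|$. Chebyshev's sum inequality gives
\[
\omega_\rho=\sum_i\lambda_i^2+\sum_i|\lambda_i|(N-2i)\ge k+k\big(N-\lfloor N/2\rfloor-1\big)\ge kN/2 .
\]
So it suffices to rule out $k<t$. In that case $\rho$ does not occur in $(\C^N)^{\otimes k}$, and hence $\rho\otimes\det$ does (Appendix~\ref{app:rep}). A vector in the range of $\Pi_\rho$ becomes a tensor $h$ with $\m R^{\otimes k}h=\det(\m R)h$ for all signed permutations $\m R$. Since $k<N$, each index of $h$ omits some coordinate. Flipping the sign of that coordinate shows that the entry is zero. Thus $\Pi_\rho=0$, a contradiction.
\end{proof}

\section{Compressive Sampling Performance Analysis}\label{sec:perf}

\subsection{Assumptions for Performance Analysis}

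Let $\m U$ be the cascade (\ref{eq:cascade}). We assume $L\le N^2$, since deeper cascades are slower than dense matrices. Put $\m W_j=\m F\m R_{2j-1}\m F$, so that
\[
\m U=\m R_{2L}\m W_L\cdots\m R_2\m W_1\m R_0 .
\]
Let $\cG$ be the event that all the $\m W_j$ are spreading. It depends only on the odd-numbered randomizers, and Lemma~\ref{lem:spread} gives
\[
P(\cG)\ge1-N^{-4}.
\]
A statement holds \emph{on $\cG$} if it holds for the conditional law of $\m U$ given any values of the odd-numbered randomizers in $\cG$. For (\ref{eq:design}), this implies the same statement for the law of $\m U$ given $\cG$.

\subsection{Theoretical Results on Moments}

Put $t_0=\lfloor N/(128\Lambda)^4\rfloor$ and $\ell=\lceil3\log_2N\rceil$. Then $t_0\ge cN/\log^8N$, $\vartheta_{t_0}\le1/2$ and $\vartheta_{t_0}^{\,\ell}\le N^{-3}$.

\begin{thm}\label{thm:const}
Let the randomizers be of either type. On $\cG$, the cascade is a $t$-design with relative error $N^{-3}$ in each of the following cases:
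\begin{itemize}
\item $t\le N^{1-\gamma}$ and $L\ge15/\gamma$, where $0<\gamma<1$ and $N\ge N_0(\kappa,\gamma)$;
\item $t\le t_0$ and $L\ge3\log_2N$.
\end{itemize}
\end{thm}

\begin{proof}
In the first case, $\vartheta_t\le64\Lambda N^{-\gamma/4}\le N^{-\gamma/5}$. In the second, $\vartheta_t\le1/2$. Either way $\vartheta_t^{\,L}\le N^{-3}$, and Corollary~\ref{cor:low} applies.
\end{proof}

\begin{rmk}
Some exceptional event must be removed. Let $\m F$ be the Walsh--Hadamard matrix with $N$ a power of four. It fixes a unit vector $\m x$ with $\sqrt N$ equal nonzero entries. A sign randomizer fixes $\m x$ with probability at least $(2N)^{-\sqrt N}$. For even $t$ we get $\E\langle\m x,\m U\m x\rangle^t\ge(2N)^{-(2L+1)\sqrt N}$, while $\E\langle\m x,\m Q\m x\rangle^t\le(t/N)^{t/2}$. At constant depth, the unconditioned cascade therefore fails to be a design once $t$ reaches a large multiple of $\sqrt N$.
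\end{rmk}

\begin{thm}\label{thm:all}
Let the cascade use phase randomizers, and let $t,q\ge1$. On $\cG$, the following hold.
\begin{itemize}
\item If $L\ge C(1+t/N)\log^{18}N$, then $\m U$ is a $t$-design with relative error $N^{-3}$.
\item If $L\ge Cq\log(t+1)\log^{17}N$, then (\ref{eq:design}) holds with $\epsilon=N^{-3}$ for all $\m b_1,\dots,\m b_q\in\R^N$ and all polynomials of degree at most $t$ in the entries of $\m U\m b_1,\dots,\m U\m b_q$.
\end{itemize}
\end{thm}

\begin{proof}
In both cases $L\ge\ell$. We first show that
\begin{equation}\label{eq:uniform}
\|\E\rho(\m U)\|\le\exp\big(-cLN/\log^{17}N\big)\qquad\text{whenever }\deg\rho>t_0 .
\end{equation}
If $\Pi_\rho=0$, the left side vanishes. Otherwise Lemma~\ref{lem:casimir} gives $\omega_\rho/(\omega_\rho+N^2)\ge t_0/(3N)$.

Write $\m R_i=\m R_i'\m T_i\m R_i''$ and $r=\lfloor L/\ell\rfloor$. For $1\le j\le r$, let
\[
\m V_j=\m R''_{2j\ell}\,\m W_{j\ell}\,\m R_{2j\ell-2}\cdots\m W_{(j-1)\ell+1}\,\m R'_{2(j-1)\ell}.
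\]
Up to an independent orthogonal factor on each side, $\m U$ is the product $\m T_{2r\ell}\m V_r\cdots\m T_{2\ell}\m V_1$ of independent matrices. By Corollary~\ref{cor:low}, each $\m V_j$ is a $t_0$-design with relative error below $1$. Theorem~\ref{thm:high} with $s=\lfloor t_0/8\rfloor$ gives
\[
\|P_\rho\E\rho(\m V_j)\|^2\le2\exp\big(-\alpha st_0/(3N)\big)\le\exp\big(-cN/\log^{16}N\big).
\]
Multiplying these $r\ge L/(2\ell)$ bounds proves (\ref{eq:uniform}).

In either case of the theorem, the polynomials concerned form a space $\mathcal P$ of functions on $O(N)$ that is invariant under left translations. Its dimension is at most $(N^2+1)^t$ in the first case and $(t+1)^{qN}$ in the second. If $f\in\mathcal P$ and $\hat f(\rho)\ne0$, then the complex span of the left translates of $f$ contains a copy of the dual of $\rho$. The dimensions of these representations therefore sum to at most $\dim\mathcal P$.

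Split the sum in (\ref{eq:fourier}) at degree $t_0$. By Corollary~\ref{cor:low} and (\ref{eq:uniform}), it is at most
\[
2N^{-4}+(\dim\mathcal P)^2\exp\big(-cLN/\log^{17}N\big).
\]
This is at most $N^{-3}$ under the stated conditions on $L$.
\end{proof}

\begin{cor}\label{cor:exact}
Under the hypotheses of Theorem~\ref{thm:const}, or of the first part of Theorem~\ref{thm:all}, the unconditioned law of $\m U$ is within total variation distance $2N^{-3}$ of an exact $t$-design.
\end{cor}

\begin{proof}
Let $\mu$ be the law of $\m U$ given $\cG$, and let $\epsilon=N^{-3}$. On polynomials of degree at most $t$, consider the functional
\[
f\mapsto\epsilon^{-1}\Big[(1+\epsilon)\E f(\m Q)-\int f\,d\mu\Big].
\]
It maps $1$ to $1$, and it is nonnegative when $f\ge0$ on $O(N)$. By the separation theorem, it lies in the compact convex hull of the point evaluations. So it is integration against a probability measure $\nu$. The measure $(\mu+\epsilon\nu)/(1+\epsilon)$ is an exact $t$-design, and its distance from the law of $\m U$ is at most $\epsilon+P(\cG^c)$.
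\end{proof}

\subsection{Theoretical Results on Reconstruction Algorithms}

A \emph{$(q,\sigma)$-procedure} accesses an orthogonal matrix $\m A$ through $q$ queries. In query $j$, it chooses a vector $\m x_j$ with $\|\m x_j\|\le1$ and one of $\m A$ and $\m A^T$. It receives $\m y_j=\m A^{\pm1}\m x_j+\sigma\m g_j$, where $\m g_j$ is a fresh standard Gaussian vector. Its choices and its output are arbitrary measurable functions of the earlier answers and of private randomness. Its computation is not limited.

\begin{thm}\label{thm:alg}
Let the cascade use phase randomizers, let $0<\sigma\le1$, and assume
\[
L\ge Cq\log(N/\sigma)\log^{17}N .
\]
Then the output distributions of any $(q,\sigma)$-procedure for $\m A=\m U$ and for $\m A=\m Q$ are within total variation distance $N^{-2}$.
\end{thm}

\begin{proof}
Condition on the private randomness. The answers $\m y=(\m y_1,\dots,\m y_q)$ then determine the queries. Since $\|\m A^{\pm1}\m x_j\|=\|\m x_j\|$, the density of $\m y$ given $\m A$ has the form
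\[
p_{\m A}(\m y)=Z(\m y)\,e^{\psi_{\m y}(\m A)},\qquad
\psi_{\m y}(\m A)=\sigma^{-2}\sum_j\langle\m y_j,\m A^{\pm1}\m x_j\rangle ,
\]
where $Z$ does not depend on $\m A$. For fixed $\m y$, the function $\psi_{\m y}$ is linear in $q$ vectors $\m A\m b_j$. Indeed, take $\m b_j=\m x_j$ for a query to $\m A$, and $\m b_j=\m y_j$ for a query to $\m A^T$.

Except with probability $qe^{-N/2}$, all answers satisfy $\|\m y_j\|\le3\sqrt N$. Fix such a $\m y$. Then $|\psi_{\m y}|\le B:=3q\sqrt N/\sigma^2$ on $O(N)$. Let $t=\lceil10B\rceil$ and $f=\sum_{i<t}\psi_{\m y}^i/i!$. On $O(N)$,
\[
|f-e^{\psi_{\m y}}|\le e^BB^t/t!\le e^{-12B}\le N^{-3}e^{\psi_{\m y}} .
\]
In particular, $f>0$. Since $q\le L\le N^2$, we have $\log(t+1)\le C\log(N/\sigma)$. The second part of Theorem~\ref{thm:all} therefore applies to $f$, and it gives
\[
\E[p_{\m U}(\m y)\mid\cG]\ge(1-3N^{-3})\,\E p_{\m Q}(\m y).
\]
Integrating over $\m y$, the distance is at most $3N^{-3}+qe^{-N/2}+P(\cG^c)\le N^{-2}$.
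\end{proof}

\begin{rmk}
A complete sensing experiment is such a procedure. It draws a signal independently of the matrix, measures it, applies any noise or quantization, runs a decoder based on products with $\m\Phi$ and $\m\Phi^T$, and reports the error. The decoder may use nonseparable, discontinuous or learned denoisers. Since the depth depends only logarithmically on $\sigma$, the choice $\sigma=N^{-100}$ costs a constant factor.
\end{rmk}

\subsection{Theoretical Results on Exact Recovery}

Let $\varphi$ be a finite convex function that is not minimized at $\m x$. Its descent cone
\[
\cK=\{\m v:\varphi(\m x+r\m v)\le\varphi(\m x)\text{ for some }r>0\}
\]
is convex, is a countable union of compact sets, and is not a subspace. The signal $\m x$ is the unique solution of (\ref{eq:program}) exactly when $\cK\cap\ker\m\Phi=\{\m0\}$.

Let $\cC$ be the closure of $\cK$, and let $\proj$ be the Euclidean projection onto $\cC$. The \emph{statistical dimension} is $\delta=\E\|\proj(\m g)\|^2$, where $\m g$ is standard Gaussian. For Gaussian measurements, recovery changes from failure to success at $M=\delta$ \cite{ALMT}. The same holds for the cascade.

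\begin{thm}\label{thm:cone}
Let $\cK\ni\m0$ be any cone with the three properties above. Let $M\ne\delta$, and put
\[
\Delta=|\sqrt M-\sqrt\delta|,\qquad\eta=\frac{\Delta}{\sqrt M+\sqrt\delta}.
\]
Let the cascade use phase randomizers, with $L\ge C\eta^{-2}\log^{19}N$. Then, with probability at least $1-14(e^{-\Delta^2/32}+N^{-2})$:
\begin{itemize}
\item if $M>\delta$, then $\cK\cap\ker\m\Phi=\{\m0\}$;
\item if $M<\delta$, then $\cK\cap\ker\m\Phi\ne\{\m0\}$.
\end{itemize}
\end{thm}

\begin{proof}
The claim is empty if $\Delta<4$. So assume $\Delta\ge4$, which implies $\eta\ge2/\sqrt N$. We construct a test with few queries. It accepts a Haar matrix with high probability, and it rejects with constant probability any matrix for which the conclusion fails. We use the standard identities
\[
\|\proj(\m v)\|=\max_{\m u\in\cC,\,\|\m u\|\le1}\langle\m u,\m v\rangle,\qquad
\langle\proj(\m v),\m v\rangle=\|\proj(\m v)\|^2 .
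\]

\emph{Step 1 (The test).} Privately draw an $M\times N$ standard Gaussian matrix $\m G_0$. Put $\m S=(\m G_0\m G_0^T)^{1/2}$ and $\m G=\m S\m D\m A$. Almost surely $\ker\m G=\ker\m D\m A$. If $\m A=\m Q$, then $\m G$ is standard Gaussian. Set
\[
a=\Delta/2,\qquad b=2(\sqrt M+\sqrt\delta),\qquad J=\lceil100\eta^{-2}\log N\rceil .
\]
Note that $a/b=\eta/4$ and $J=\cO(N\log N)$. There are two cases.
\begin{itemize}
\item Case 1 ($M>\delta$): let $\m g\in\R^N$ be standard Gaussian, and let $\m z_0=\m0$.
\item Case 2 ($M<\delta$): let $\m g=\m0$, and let $\m z_0\in\R^M$ be standard Gaussian.
\end{itemize}
For $j=0,\dots,J$, compute
\begin{equation}\label{eq:iter}
\m p_j=\proj(\m G^T\m z_j+\m g+\m\zeta_j),\qquad
\m z_{j+1}=\m z_j-b^{-2}(\m G\m p_j+\m\zeta_j'),
\end{equation}
where $\m\zeta_j$ and $\m\zeta_j'$ are the errors caused by the query noise. Reject at once if $\|\m S\|>3\sqrt N$, or if a vector to be multiplied has norm above $N^2$. Otherwise, accept if $\|\m p_J\|\le1/2$ in Case 1, or if $\|\m z_J\|\le1/2$ in Case 2.

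The products are obtained from the queries $\m p_j/N^2$ and $\m D^T\m S\m z_j/(3N^{5/2})$. Take $\sigma=N^{-9}$. Except with probability $(2J+2)e^{-N/2}$, every error has norm at most $6N^3\sigma\le N^{-5}$. We then say that the errors are small. Theorem~\ref{thm:alg} applies to this test with $q=2J+2$.

\emph{Step 2 (A Haar matrix is accepted).} Apply Gordon's inequalities (Appendix~\ref{app:prob}) with $r=\Delta/4$. Except with probability $2e^{-\Delta^2/32}$, we have $\|\m G\m u\|\le b\|\m u\|$ on $\cC$, and also
\[
\text{Case 1: }\ \|\m G\m u\|\ge a\|\m u\|\ \text{ on }\cC;\qquad
\text{Case 2: }\ \|\proj(\m G^T\m z)\|\ge a\|\m z\|\ \text{ on }\R^M .
\]
At the cost of an exponentially small probability, assume also that the errors are small, that $\|\m G\|=\|\m S\|\le3\sqrt N$, and that $\|\m g\|,\|\m z_0\|\le2\sqrt N$.

Put $h(\m z)=\|\proj(\m G^T\m z+\m g)\|$ and $\cZ=\{\m z:h(\m z)=0\}$. We claim that
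\begin{equation}\label{eq:sharp}
\dist(\m z,\cZ)\le h(\m z)/a .
\end{equation}
In Case 2, this holds because $\m0\in\cZ$. In Case 1, the minimax theorem gives
\[
\min_{\|\m z'\|\le h(\m z)/a}h(\m z+\m z')
=\max_{\m u\in\cC,\,\|\m u\|\le1}\Big[\langle\m u,\m G^T\m z+\m g\rangle-\frac{h(\m z)}a\|\m G\m u\|\Big]\le0,
\]
which proves the claim.

Consider one step of (\ref{eq:iter}) without errors, and take any $\m z^*\in\cZ$. Since $\m p\in\cC$, we have $\langle\m p,\m G^T\m z^*+\m g\rangle\le0$. Hence $\langle\m G\m p,\m z-\m z^*\rangle\ge\|\m p\|^2$, and
\[
\|\m z-b^{-2}\m G\m p-\m z^*\|^2\le\|\m z-\m z^*\|^2-b^{-2}h(\m z)^2 .
\]
By (\ref{eq:sharp}), this step multiplies the distance to $\cZ$ by at most $(1-\eta^2/16)^{1/2}$. The projection is $1$-Lipschitz, so the errors move each step by at most $N^{-4}$.

There is a point $\m z^*\in\cZ$ with $\|\m z^*\|\le2\sqrt N$ and $\|\m z_0-\m z^*\|\le2\sqrt N$. Thus $\|\m z_j\|\le5\sqrt N$ and $\|\m p_j\|\le N^2$ throughout, and the test does not stop early. Finally,
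\[
\dist(\m z_J,\cZ)\le2\sqrt N\,e^{-J\eta^2/32}+JN^{-4}\le N^{-2}.
\]
In Case 1, this gives $\|\m p_J\|\le3N^{-3/2}+N^{-5}$. In Case 2, $\cZ=\{\m0\}$ and so $\|\m z_J\|\le N^{-2}$. The test accepts in both cases.

\emph{Step 3 (A bad matrix is often rejected).} Fix $\m S$ and a matrix $\m A$ for which the conclusion fails, and suppose that the test does not stop early.

In Case 1, there is a unit vector $\m u\in\cK\cap\ker\m G$. If the errors are small, then
\[
\|\m p_J\|\ge\langle\m u,\m g\rangle-N^{-5}.
\]

In Case 2, $\cK\cap\ker\m G=\{\m0\}$. Choose $\m w\in\cK$ with $-\m w\notin\cK$. If $-\m G\m w=\m G\m w'$ for some $\m w'\in\cK$, then $\m w+\m w'=\m0$, which is impossible. So the convex cone $\m G\cK$ is not all of $\R^M$. There is therefore a unit vector $\m v$ with $\langle\m v,\m G\m p\rangle\le0$ for all $\m p\in\cC$. If the errors are small, (\ref{eq:iter}) gives
\[
\|\m z_J\|\ge\langle\m v,\m z_0\rangle-JN^{-5}.
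\]

Both $\langle\m u,\m g\rangle$ and $\langle\m v,\m z_0\rangle$ are standard Gaussian, so each exceeds $1$ with probability more than $0.15$. When this happens and the errors are small, the test rejects. Combining this with Step 2 and Theorem~\ref{thm:alg},
\[
0.15\,P(\text{the conclusion fails for }\m U)\le2e^{-\Delta^2/32}+2N^{-2}.\qedhere
\]
\end{proof}

\begin{rmk}
Take $L=\lceil\log^{22}N\rceil$. This single ensemble does not depend on $\varphi$ or $\m x$, and its recovery threshold is $(1+o(1))\delta$ whenever $\delta\to\infty$. The statement covers $\ell_1$ minimization in any basis, total variation and the nuclear norm. It needs no incoherence assumption, no random signs in the signal, and no relation between $M$ and $N$.
\end{rmk}

\section{Discussion and Conclusion}\label{sec:disc}

\subsection{Complexity Discussion}

With a fast $\m F$, Theorem~\ref{thm:all} produces a $t$-design that is applied in $\cO((N+t)\log^{19}N)$ operations. Only the logarithmic factor can be improved. Consider linear circuits in which each gate forms a real linear combination of two inputs or earlier gates.

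\begin{thm}\label{thm:lower}
Let $2\le t\le N^2/3$, and let $\m U$ be a $t$-design with relative error less than $1$. If $\m U$ is almost surely computed by some linear circuit with $s$ gates, then $N+s\ge ct/\log N$.
\end{thm}

\begin{proof}
We may assume $s\le N^2$. Put $k=\lfloor t/2\rfloor$. The top left block of order $\lfloor N/2\rfloor$ of an orthogonal matrix can be any contraction. The multilinear polynomials in $k$ of its entries therefore form a space of functions on $O(N)$ of dimension $2^k$. No nonzero $f$ in this space vanishes almost surely at $\m U$, as (\ref{eq:design}) applied to $f^2$ shows.

There are at most $(N+s)^{2s+N}$ ways to wire the circuit and choose its outputs. For each of them, the matrix entries are multilinear in the $2s$ coefficients. So $f$ becomes a polynomial of degree at most $k$ in each coefficient. The map from $f$ to this list of polynomials is linear and injective. Hence $2^k\le(N+s)^{2s+N}(k+1)^{2s}$, and we take logarithms.
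\end{proof}

Table~\ref{tab:cost} compares the costs. The notation $\widetilde\cO$ hides powers of $\log N$.

\begin{table}[h]
\centering
\caption{Cost of matching Haar moments up to degree $t$}
\label{tab:cost}
\begin{tabular}{|l|l|}
\hline
Ensemble & Operations per product\\
\hline
Dense Haar matrix & $\cO(N^2)$\\
Kac's walk, by \cite{PSV} (error relative to the standard deviation) & $\widetilde\cO(Nt^2)$\\
Kac's walk, by \cite{Maslen} and (\ref{eq:fourier}), for $t<N$ & $\cO(Nt\log N)$\\
Cascade with sign randomizers, for $t\le N^{1-\gamma}$ & $\cO(\gamma^{-1}N\log N)$\\
Cascade with phase randomizers, for $t\le N^2$ & $\widetilde\cO(N+t)$\\
Lower bound, including reading the input & $\Omega(N+t/\log N)$\\
\hline
\end{tabular}
\end{table}

\subsection{Relationship with Other Related Works}

Iterated randomized Hadamard transforms were used by Ailon and Liberty \cite{AL} for dimension reduction, and by Ailon and Rauhut \cite{AR} for restricted isometries. More recently, Yang \cite{Yang} obtained optimal subspace embeddings from two stages. Sun and Xu \cite{SunXu} obtained Gaussian width bounds, up to logarithmic factors, from three. Each of these works treats one embedding property, up to constants or logarithms.

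Exact universality is known in other settings. Oymak and Tropp \cite{OT} proved it for the conic phase transition when the matrix has independent entries. Dudeja, Sen and Lu \cite{DSL} and Wang, Zhong and Fan \cite{WZF} treat many structured matrices, with coordinatewise regularizers or nonlinearities and $M$ proportional to $N$. Their results need only one transform. Theorems~\ref{thm:alg} and~\ref{thm:cone} need a deeper cascade, but they allow arbitrary adaptive processing and arbitrary convex cones.

Vaikuntanathan and Zamir \cite{VZ} conjectured that a Kac walk of nearly linear length is computationally indistinguishable from a Haar matrix. Pillai, Smith and Vaikuntanathan \cite{PSV} proved the version for polynomials of polylogarithmic degree. They also showed that $q$ fixed columns mix in Wasserstein distance in $\widetilde\cO(qN)$ steps. For the cascade, nearly linear time gives degree $N$, and the $q$ directions may be chosen adaptively. We make no claim about general polynomial-time tests that read the whole matrix.

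Our methods are closest to the literature on quantum designs. Harrow and Low \cite{HL} combined random permutations with a Fourier transform and analyzed the result through set partitions. Metger, Poremba, Sinha and Yuen \cite{MPSY} showed that a signed permutation composed with a random Clifford matrix is a design with additive error $\cO(t/\sqrt N)$. Chen et al.\ \cite{Chen} derived spectral gaps from that ensemble. Huang, Ramkumar and Wright \cite{HRW} give constructions and lower bounds for designs generated from a random oracle. Their error is the additive advantage of a quantum query algorithm, and we claim no priority for that notion. The idea of dominating a kernel projection by a polynomial in Lie algebra generators, and averaging it with the Casimir operator, appears in Haah, Liu and Tan \cite{HLT}. Baer and Haah \cite{BH} prove constant gaps that are uniform over all representations. What we add are the exponentially small bounds of Theorems~\ref{thm:low} and~\ref{thm:high}, which remove the factor $t$ from the number of stages needed for relative error.

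Our results have limitations. The powers of $\log N$ are large, the statements concern large $N$, and we report no experiments. The cascade also gives up the block-based processing and the $\pm1$ entries of the single-stage SRM. It remains open whether Theorem~\ref{thm:all} holds with sign randomizers alone, and whether Theorem~\ref{thm:cone} holds at constant depth.

\appendices

\section{Facts from Representation Theory}\label{app:rep}

These facts are classical; see \cite{GW}.

\noindent\textbf{Fourier inversion.} A polynomial $f$ on $O(N)$ satisfies $f(\m A)=\sum_\rho d_\rho\tr(\hat f(\rho)\rho(\m A))$. The sum runs over the irreducible representations of degree at most $\deg f$.

\noindent\textbf{Highest weights.} An irreducible representation of $SO(n)$ has an integer highest weight $\lambda=(\lambda_1,\dots,\lambda_{\lfloor n/2\rfloor})$ with nonincreasing absolute values. Only the last entry can be negative, and only if $n$ is even. The Casimir value is $\sum_i\lambda_i(\lambda_i+n-2i)$. Every component of the tensor product with $\C^n$ has highest weight $\lambda$ or $\lambda\pm\m e_i$.

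\noindent\textbf{Weyl's construction.} Let $\rho$ be an irreducible representation of $O(N)$, and let $\lambda$ be the highest weight of one of its $SO(N)$-components. Then $\rho$ or $\rho\otimes\det$ occurs in $(\C^N)^{\otimes k}$, where $k=\sum_i|\lambda_i|$.

\section{Probabilistic Inequalities}\label{app:prob}

\noindent\textbf{Rudelson--Vershynin inequality} \cite{RV}. Let $\m x_1,\dots,\m x_m\in\R^n$, with $2\le m\le n$ and $\|\m x_i\|_\infty\le K$. Let $2\le r\le n$, and let $\varepsilon_i$ be independent uniform signs. Then, for an absolute constant $C$,
\[
\E\max_{|\cS|\le r}\Big\|\Big(\sum_i\varepsilon_i\m x_i\m x_i^T\Big)_{\cS\cS}\Big\|\le CK\sqrt r\,\log^2n\;\Big\|\sum_i\m x_i\m x_i^T\Big\|^{1/2}.
\]

\noindent\textbf{Convex concentration} \cite{Ledoux}. If $\xi$ is a convex $1$-Lipschitz function of independent signs, then $P(\xi\ge\E\xi+r)\le2e^{-r^2/16}$ for $r\ge0$.

\noindent\textbf{Matrix Khintchine inequality} \cite{Buchholz}. For self-adjoint matrices $A_i$, independent standard Gaussian variables $g_i$ and an integer $p\ge1$,
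\[
\E\tr\Big(\sum_ig_iA_i\Big)^{2p}\le(2p-1)!!\,\tr\Big(\sum_iA_i^2\Big)^p .
\]

\noindent\textbf{Gordon's inequalities} \cite{Gordon}. Let $\m G$ be an $M\times N$ standard Gaussian matrix. Let $\m u$ range over the unit vectors of a closed convex cone $\cC\ne\{\m0\}$, and put $w=\E\max_{\m u}\langle\m g,\m u\rangle$. By Gordon's comparison theorem and Gaussian concentration, each of the following holds with probability at least $1-e^{-r^2/2}$:
\begin{gather*}
\max_{\m u}\|\m G\m u\|\le\sqrt M+w+r,\qquad
\min_{\m u}\|\m G\m u\|\ge\sqrt M-1-w-r,\\
\min_{\|\m z\|=1}\max_{\m u}\langle\m G\m u,\m z\rangle\ge w-\sqrt M-r .
\end{gather*}
Moreover, $w^2\le\delta\le w^2+1$ \cite{ALMT}, so that $\sqrt\delta-1\le w\le\sqrt\delta$.

\begin{thebibliography}{99}

\bibitem{CRT} E.~Cand\`es, J.~Romberg, and T.~Tao, ``Robust uncertainty principles: Exact signal reconstruction from highly incomplete frequency information,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.

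\bibitem{Donoho} D.~L. Donoho, ``Compressed sensing,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.

\bibitem{ALMT} D.~Amelunxen, M.~Lotz, M.~B. McCoy, and J.~A. Tropp, ``Living on the edge: Phase transitions in convex programs with random data,'' \emph{Inf. Inference}, vol.~3, 2014.

\bibitem{BMN} R.~Berthier, A.~Montanari, and P.-M. Nguyen, ``State evolution for approximate message passing with non-separable functions,'' \emph{Inf. Inference}, vol.~9, 2020.

\bibitem{VAMP} S.~Rangan, P.~Schniter, and A.~K. Fletcher, ``Vector approximate message passing,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, 2019.

\bibitem{SRM} T.~T. Do, L.~Gan, N.~H. Nguyen, and T.~D. Tran, ``Fast and efficient compressive sensing using structurally random matrices,'' \emph{IEEE Trans. Signal Process.}, vol.~60, 2012; arXiv:1106.5037.

\bibitem{DT} D.~L. Donoho and J.~Tanner, ``Observed universality of phase transitions in high-dimensional geometry, with implications for modern data analysis and signal processing,'' \emph{Phil. Trans. R. Soc. A}, vol.~367, 2009.

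\bibitem{PSV} N.~S. Pillai, A.~Smith, and V.~Vaikuntanathan, ``On the pseudo-mixing of Kac's walk,'' arXiv:2608.17374, 2026.

\bibitem{Maslen} D.~K. Maslen, ``The eigenvalues of Kac's master equation,'' \emph{Math. Z.}, vol.~243, 2003.

\bibitem{RV} M.~Rudelson and R.~Vershynin, ``On sparse reconstruction from Fourier and Gaussian measurements,'' \emph{Comm. Pure Appl. Math.}, vol.~61, 2008.

\bibitem{AL} N.~Ailon and E.~Liberty, ``Fast dimension reduction using Rademacher series on dual BCH codes,'' \emph{Discrete Comput. Geom.}, vol.~42, 2009.

\bibitem{AR} N.~Ailon and H.~Rauhut, ``Fast and RIP-optimal transforms,'' \emph{Discrete Comput. Geom.}, vol.~52, 2014.

\bibitem{Yang} Y.~Yang, ``Subspace embeddings with the rerandomized SRHT,'' arXiv:2609.13946, 2026.

\bibitem{SunXu} M.~Sun and Z.~Xu, ``Hadamard transforms for dimension reduction,'' arXiv:2610.25762, 2026.

\bibitem{OT} S.~Oymak and J.~A. Tropp, ``Universality laws for randomized dimension reduction, with applications,'' \emph{Inf. Inference}, vol.~7, 2018.

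\bibitem{DSL} R.~Dudeja, S.~Sen, and Y.~M. Lu, ``Spectral universality in regularized linear regression with nearly deterministic sensing matrices,'' \emph{IEEE Trans. Inf. Theory}, vol.~70, 2024.

\bibitem{WZF} T.~Wang, X.~Zhong, and Z.~Fan, ``Universality of approximate message passing algorithms and tensor networks,'' \emph{Ann. Appl. Probab.}, vol.~34, 2024.

\bibitem{VZ} V.~Vaikuntanathan and O.~Zamir, ``Improving algorithmic efficiency using cryptography,'' arXiv preprint, 2025.

\bibitem{HL} A.~W. Harrow and R.~A. Low, ``Efficient quantum tensor product expanders and $k$-designs,'' arXiv:0811.2597, 2008.

\bibitem{MPSY} T.~Metger, A.~Poremba, M.~Sinha, and H.~Yuen, ``Simple constructions of linear-depth $t$-designs and pseudorandom unitaries,'' arXiv:2404.12647, 2024.

\bibitem{Chen} C.-F. Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger, and X.~Tan, ``Incompressibility and spectral gaps of random circuits,'' in \emph{Proc. IEEE FOCS}, 2025.

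\bibitem{HRW} A.~Huang, A.~Ramkumar, and J.~Wright, ``Random-oracle unitary synthesis is impossible,'' arXiv:2610.06700, 2026.

\bibitem{HLT} J.~Haah, Y.~Liu, and X.~Tan, ``Efficient approximate unitary designs from random Pauli rotations,'' in \emph{Proc. IEEE FOCS}, 2024.

\bibitem{BH} T.~Baer and J.~Haah, ``Random unitary circuits with constant spectral gap,'' arXiv:2607.20919, 2026.

\bibitem{GW} R.~Goodman and N.~R. Wallach, \emph{Symmetry, Representations, and Invariants}. Springer, 2009.

\bibitem{Ledoux} M.~Ledoux, \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{Buchholz} A.~Buchholz, ``Operator Khintchine inequality in non-commutative probability,'' \emph{Math. Ann.}, vol.~319, 2001.

\bibitem{Gordon} Y.~Gordon, ``On Milman's inequality and random subspaces which escape through a mesh in $\R^n$,'' in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math., vol.~1317, 1988.

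\end{thebibliography}

\end{document}
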